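\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\title{Anti-self-dual Metrics with Circle Symmetry:\\ an Equivariant Taubes Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed oriented $4$-manifold with a circle action that has a fixed point carries an invariant anti-self-dual metric after finitely many equivariant blow-ups. For the $4$-manifold obtained by spinning a compact $3$-manifold around its boundary, we bound the number of blow-ups by an explicit linear function of Betti numbers.
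\end{abstract}

\section{Introduction}

Let $X$ be a closed connected oriented $4$-manifold. A metric on $X$ is \textit{anti-self-dual} if its self-dual Weyl tensor $W^+$ vanishes. In \cite{Tau92}, Taubes proves that $X\#k\CPb$ has such a metric for all large $k$. Many of the known examples have a circle of symmetries. They include LeBrun's metrics on $k\CPb$ and on blown-up ruled surfaces \cite{LeB91a,LeB91b}, Joyce's toric metrics \cite{Joy95}, and the equivariant connected sums of Pedersen and Poon \cite{PP95}.

\medskip

It is natural to ask which group actions preserve an anti-self-dual metric, and in particular whether Taubes' theorem holds equivariantly. For the $2$-torus it does not. By Fujiki's solution of Joyce's conjecture \cite{Fuj00}, a closed anti-self-dual manifold with $T^2$-symmetry and non-zero Euler characteristic is $k\CPb$ with a Joyce metric. For the circle, Taubes' method does not apply. He cancels $W^+$ by blowing up points spread over the whole manifold, whereas an equivariant blow-up can only be made at a fixed point.

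\medskip

The closest result that we know for the circle is due to Kim. Let $Y$ be a compact connected oriented $3$-manifold with non-empty boundary. Its \textit{spin} is $S(Y)=\partial(Y\times D^2)$, on which the circle acts by rotating the disc. Kim \cite{Kim93} (see also \cite[Theorem 2.1]{AKO}) constructs invariant anti-self-dual metrics on $S(Y)\#k\CPb$ for large $k$, provided that the interior of $Y$ is convex cocompact hyperbolic and that $H_2(\partial Y;\R)$ has image of codimension at most one in $H_2(Y;\R)$. Such metrics are studied further in \cite{AKO} and \cite{BL17}.

\medskip

In this article we settle the question for all circle actions.

\begin{thm}\label{main}
Let $X$ be a closed connected oriented $4$-manifold with a smooth effective circle action that has a fixed point. There is a manifold $\widetilde X$, obtained from $X$ by finitely many equivariant blow-ups, which carries a circle-invariant anti-self-dual metric. Every further equivariant blow-up of $\widetilde X$ carries one as well.
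\end{thm}

Nothing is assumed about the fundamental group, the orbit space or the isotropy groups. The fixed point is needed. Without one there is nothing to blow up and the signature is zero, so an anti-self-dual metric would be conformally flat; $T^2\times S^2$ has no such metric \cite{Kui50}. Thus \textit{a circle action preserves an anti-self-dual metric after equivariant blow-ups if and only if it has a fixed point or preserves a conformally flat metric.}

\medskip

For spins we remove both of Kim's hypotheses, and we obtain an explicit bound.

\begin{thm}\label{spun}
Let $Y$ be any compact connected oriented $3$-manifold whose boundary has $c\ge1$ components. For every
$$k\ge 10c+2b_2(Y),$$
some equivariant blow-up $S(Y)\#k\CPb$ carries an invariant anti-self-dual metric. If the interior of $Y$ is convex cocompact hyperbolic, then $k\ge 2b_2(Y)$ suffices.
\end{thm}

For instance, $j\CP^2\#k\CPb$ has an anti-self-dual metric with a Killing field whenever $k\ge 13j+10$. Also, the fundamental group of any rational homology $3$-sphere is that of an anti-self-dual manifold with $b_2=10$. See Example~\ref{examples}.

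\medskip

The idea of the proof is that blow-ups at fixed points can change the geometry of the whole orbit space. An arc in $X/S^1$ with both ends on the boundary is the image of a $2$-sphere of self-intersection zero. We blow up five times on this sphere and contract two chains of spheres. The arc then becomes an orbifold locus of order $7$, and the cost does not depend on how it is knotted. For suitably knotted arcs the orbit space becomes a hyperbolic orbifold. There LeBrun's ansatz \cite{LeB91a} produces anti-self-dual orbifolds from sums of Green's functions. We show that the poles can be placed so that the invariant deformation theory is unobstructed, and we then resolve the singular points by toric scalar-flat K\"ahler ALE spaces.

The local blow-up pattern is the one that Rollin and Singer \cite{RS05} use for ruled surfaces. LeBrun and Maskit \cite{LM08} resolve an orbifold coming from the Kleinian group $\Z_2*\Z_3$ in a similar way, to obtain metrics on $5\CPb$.

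\medskip

We do not expect the constants in Theorem~\ref{spun} to be optimal.

\begin{question}
What is the least $k$ such that $S(Y)\#k\CPb$ has an invariant anti-self-dual metric for every rational homology ball $Y$?
\end{question}

\paragraph{Outline of the article.} Section~\ref{prelim} reduces the problem to actions without isolated fixed points and collects the tools from anti-self-dual geometry. Section~\ref{construction} constructs unobstructed metrics over hyperbolic orbifolds. Section~\ref{orbit} makes the orbit space hyperbolic and proves Theorems~\ref{main} and~\ref{spun}. The equivariant gluing result is proved in Appendix~\ref{appendix}.

\section{Preliminaries}\label{prelim}

All circle actions are smooth and effective, with period $2\pi$. Near a fixed point there are oriented complex coordinates in which the action is $(z,w)\mapsto(e^{iat}z,e^{ibt}w)$. The coprime integers $(a,b)$ are the \textit{weights}, and they are defined up to order and a common sign. The fixed point is isolated if $ab\ne0$, and otherwise lies on a fixed surface.

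\begin{definition}
The \textbf{equivariant blow-up} at a fixed point is the complex blow-up of the origin in these coordinates. We write $X\sim X'$ if $X$ and $X'$ are related by finitely many equivariant blow-ups, blow-downs and orientation-preserving equivariant diffeomorphisms.
\end{definition}

Up to equivariant diffeomorphism a blow-up depends only on the point, and blow-ups at different points commute. By induction on the number of moves,
\begin{equation}\label{common}
X\sim X'\quad\Longrightarrow\quad X\text{ and }X'\text{ have a common iterated equivariant blow-up.}
\end{equation}
The next argument is familiar from Hamiltonian circle actions \cite{Kar99}.

\begin{prop}\label{normal}
If the action on $X$ has a fixed point, then $X\sim X_0$, where $X_0$ has a fixed surface and no isolated fixed point.
\end{prop}

\begin{proof}
Blowing up a point with weights $(a,b)$, $a>b>0$, produces two points with weights $(a-b,b)$ and $(b-a,a)$. Blowing up a point with weights $(1,1)$ produces a fixed sphere. By Euclid's algorithm we may therefore assume that $ab<0$ at every isolated fixed point. The localization formula for $\int_X1=0$ reads
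$$\sum_{\text{isolated points}}\frac1{ab}=\sum_{\text{fixed surfaces}}\Sigma\cdot\Sigma ,$$
so there is a fixed surface. We now remove the isolated fixed points one at a time. Let $m$ be the largest absolute value of a weight at such a point, attained at $p$.

Suppose $m\ge2$, and let $C$ be the component through $p$ of the fixed set of $\Z_m$. It is a closed surface disjoint from the fixed surfaces. A finite isotropy group acts faithfully by rotations on its $3$-dimensional slice, so all its non-trivial subgroups have the same fixed set there. Hence $S^1/\Z_m$ acts freely on $C$ outside finitely many fixed points, and $C$ is a sphere with two fixed points. Write their weights as $(m,-b)$ and $(-m,b')$, with the tangent weight first. Then $0<b,b'<m$, and the integer $C\cdot C=-(b+b')/m$ must be $-1$. Thus a tubular neighborhood of $C$ is the blow-up of $\C^2$ with weights $(b',-b)$, and we blow $C$ down.

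Suppose $m=1$, so that $p$ has weights $(1,-1)$. The space of free orbits is a connected $3$-manifold. By an embedded arc in it, join a coordinate disc at $p$ to a normal disc of a fixed surface. This gives an invariant sphere whose poles have weights $(1,-1)$ and $(-1,0)$. Its self-intersection is $-1$, and blowing it down leaves a point of a fixed surface.

Each step lowers the number of isolated fixed points, preserves the condition $ab<0$, and keeps a fixed surface.
\end{proof}

By the slice theorem (see \cite{Fin78}), $Y_0=X_0/S^1$ is a compact connected orientable $3$-orbifold. Its boundary is the fixed set, and its singular locus is a link in the interior, possibly empty.

\medskip

From now on, $4$-orbifolds are compact and oriented, with isolated singular points. For an anti-self-dual metric $g$, let
$$D:\Gamma(S^2T^*)\longrightarrow\Gamma(S^2_0\Lambda^+)$$
be the linearization of $W^+$ at $g$. It is conformally covariant, it annihilates Lie derivatives of $g$, and $DD^*$ is elliptic.

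\begin{definition}
A circle-invariant anti-self-dual metric is \textbf{equivariantly unobstructed} if $D^*\psi=0$ has no non-zero invariant solution. Equivalently, $D$ maps the invariant $W^{2,3}$ tensors onto the invariant $L^3$ sections.
\end{definition}

Our local models at singular points come from Joyce's ansatz, in which one superposes axisymmetric harmonic functions attached to the vertices of a polygon.

\begin{thm}[\cite{Joy95,CS04,AS12}; {\cite[Theorem 4.2]{LM08}}]\label{ale}
Let $\Gamma\subset U(1)^2$ be a finite group acting freely on $S^3$. Let $R$ be the minimal resolution of $\C^2/\Gamma$, or the blow-up of the origin if $\Gamma$ is trivial. Then $R$ has a $T^2$-invariant scalar-flat K\"ahler ALE metric. Its one-point conformal compactification $\widehat R$ is an anti-self-dual orbifold on which $D$ is surjective. The tangent cone at the added point is the $T^2$-space $\C^2/\Gamma$ with the opposite orientation.
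\end{thm}

The surjectivity is due to LeBrun and Maskit, who state it as the vanishing of $H^2(Z,\Theta_Z)$ for the twistor space $Z$. In Appendix~\ref{appendix} we deduce the following.

\begin{prop}\label{glue}
Let $M$ be an orbifold with an equivariantly unobstructed anti-self-dual metric. Let $p$ be a fixed point modelled on $\C^2/\Gamma$, with $\Gamma$ as in Theorem~\ref{ale} and the circle acting diagonally. Then the orbifold obtained by replacing a neighborhood of $p$ by $R$ has an equivariantly unobstructed anti-self-dual metric.
\end{prop}

Finally, we need the formula behind the Jones--Tod correspondence \cite{JT85}, for metrics that need not be anti-self-dual. Let $(Y,h)$ be an oriented Riemannian $3$-manifold, $V$ a positive function, and $\eta$ a connection on a circle bundle over $Y$. Orient the total space by $\vol_h\wedge\,\eta$. If $e^i$ is an orthonormal coframe of $h$, then the forms
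\begin{equation}\label{frame}
\omega^i=e^i\wedge\eta+V*e^i
\end{equation}
are self-dual, orthogonal and of constant length for $Vh+V^{-1}\eta^2$. They identify $\Lambda^+$ with the pull-back of $TY$.

\begin{lem}\label{jt}
Define a $1$-form $A$ by $*d\eta=dV+VA$. Let $E$ be the trace-free symmetric part of $\Ric_h+\nabla A+A\otimes A$. Then the metric $Vh+V^{-1}\eta^2$ has $W^+=-\frac1{2V}E$.
\end{lem}

\begin{proof}
The substitution $(h,V,A)\mapsto(V^2h,1,A+d\log V)$ multiplies the metric by $V$ and leaves the covariant tensor $E$ unchanged. So we may assume $V=1$. View the horizontal, mixed and off-diagonal blocks of the curvature operator as $2$-tensors on $Y$. By O'Neill's formulas they are, modulo multiples of $h$,
$$-\Ric_h-\tfrac34A\otimes A,\qquad-\tfrac14A\otimes A,\qquad\pm\tfrac12\nabla A .$$
Now $W^+$ is the trace-free symmetric part of half the sum of the first two blocks, plus the third. The sign depends only on the orientation. It is as stated, because for flat $h$, parallel $e^i$, any harmonic $V$ and $A=0$, the forms \eqref{frame} are closed, so that the metric is hyperk\"ahler and $W^+=0$.
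\end{proof}

For $h$ Euclidean and $V=1/(2r)$, this last metric is flat $\C^2$ with weights $(1,-1)$. We write $\eta_0$ for its connection form.

\section{Construction of anti-self-dual metrics over hyperbolic orbifolds}\label{construction}

In this section $Y$ is the conformal compactification of a connected oriented convex cocompact hyperbolic $3$-orbifold, with metric $h$ and $\partial Y\ne\emptyset$. Near a boundary point we use upper half-space coordinates $(x,y)\in\R^2\times[0,\infty)$ in a uniformizing chart. We fix a defining function $\Omega$ for $\partial Y$ such that, in these charts, $\Omega/y$ is a smooth positive function of $(x,y^2)$.

Let $P_0\to Y$ be a principal circle orbibundle whose total space is a manifold. Collapsing the fibers over $\partial Y$ gives a $4$-orbifold $M_0$, oriented as in Section~\ref{prelim}. Its singular points lie over the cone points of $\partial Y$. For a regular interior point $q$, let $G_q$ be the Green's function that vanishes on $\partial Y$, normalized by $d^*dG_q=2\pi\delta_q$.

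\begin{thm}\label{ansatz}
For some $N\ge0$ there are regular points $q_1,\dots,q_N$ of $Y$ and a connection $\eta$ such that
\begin{equation}\label{metric}
g=\Omega^2\left(Vh+V^{-1}\eta^2\right),\qquad V=1+\sum_{j=1}^NG_{q_j},\qquad d\eta=*dV,
\end{equation}
extends to an equivariantly unobstructed anti-self-dual metric on the blow-up $M$ of $M_0$ at $N$ distinct smooth fixed points. If $P_0$ has a flat connection, one may take any $N\ge2b_2(Y)$.
\end{thm}

We choose the poles in Lemma~\ref{poles}, construct the metric in Lemma~\ref{exist}, and prove that it is unobstructed in Lemma~\ref{vanish}. These three lemmas prove the theorem.

\medskip

We start with the behavior of harmonic functions at $\partial Y$. Let $u$ be harmonic near a boundary point and tend to $0$ at $\partial Y$. Then $f=u/y^2$ satisfies
$$\Delta_xf+f_{yy}+\frac3yf_y=0 ,$$
so it is a rotation-invariant harmonic function on an open subset of $\R^2\times(\R^4\setminus0)$. (The same substitution is used for toric metrics in \cite{SD21} and \cite{Fen24}.) Since $f=o(y^{-2})$, the singularity along $y=0$ is removable. Hence
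\begin{equation}\label{expansion}
u=\sum_{k\ge0}f_k(x)\,s^{k+1},\qquad s=y^2,\qquad 4(k+1)(k+2)f_{k+1}=-\Delta_xf_k ,
\end{equation}
and $u$ is real analytic in $(x,s)$. In particular, $f_0$ determines $u$. Also, $*du$ is smooth in $(x,s)$ and restricts to $2f_0\,dx^1\wedge dx^2$ on the boundary.

Let $\HH$ be the space of closed and coclosed $1$-forms $\xi$ on the interior of $Y$ such that, near $\partial Y$, we have $\xi=du$ with $u\to0$ at $\partial Y$. The natural map $\HH\to H^1(Y,\partial Y;\R)$ is injective by the maximum principle. It is also surjective: if $\xi_0$ is closed and compactly supported, the Green's function provides a function $u$, vanishing on $\partial Y$, with $\xi_0+du\in\HH$. Thus $\dim\HH=b_2(Y)$.

\begin{lem}\label{poles}
Let $e\in\HH^*$. For some $N$ there are disjoint arcs $c_1,\dots,c_N$ in the regular part of $Y$, each a short vertical segment from $\partial Y$ to an interior point $q_j$, such that
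\begin{enumerate}[(i)]
\item $\sum_j\int_{c_j}\xi=e(\xi)$ for all $\xi\in\HH$;
\item no non-zero $\xi\in\HH$ vanishes at all the points $q_j$.
\end{enumerate}
If $e=0$, one may take any $N\ge2b_2(Y)$.
\end{lem}

\begin{proof}
We may assume $\HH\ne0$. At each regular boundary point $x$ choose a chart. Let $U(x,s)\in\HH^*$ be integration along the vertical segment from $(x,0)$ to $(x,\sqrt s)$. By \eqref{expansion}, $U$ extends analytically across $s=0$. Put $\nu(x)=\partial_sU(x,0)$, so that $\nu(x)(\xi)=f_0(x)$.

Let $0\ne\xi\in\HH$. By Stokes' theorem, $\int_{\partial Y}*\xi=0$. By \eqref{expansion} and analyticity, the restriction of $*\xi$ to $\partial Y$ is not identically zero. So $\nu(x)(\xi)$ takes both signs. It follows that $0$ is an interior point of the convex hull of the vectors $\nu(x)$. By Steinitz's theorem, at most $2\dim\HH$ of these vectors already have this property. Therefore, for any $n\ge2b_2(Y)$, there are distinct points $x_1,\dots,x_n$ such that the $\nu(x_j)$ span $\HH^*$ and $\sum a_j\nu(x_j)=0$ with all $a_j>0$.

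The map
$$\Phi(s_1,\dots,s_n)=\sum_jU(x_j,s_j)$$
vanishes at $0$ and is a submersion there. Near $0$ its zero set is a manifold tangent to $(a_1,\dots,a_n)$. So $\Phi$ has a zero with small positive coordinates at which it is a submersion. The vanishing is (i) for $e=0$. The submersion property says that the functionals $\xi\mapsto\xi_{q_j}(\partial_y)$ span $\HH^*$, which gives (ii).

Now let $e$ be arbitrary. By the implicit function theorem, for every small $e'$ and every $n$-tuple $(x_j')$ near $(x_j)$, the equation $\sum U(x_j',s_j)=e'$ has a solution with small $s_j>0$ that satisfies (ii). Take $e'=e/l$ with $l$ a large integer, and use $l$ such tuples whose $ln$ entries are distinct.
\end{proof}

Let $F_0$ be the curvature of a connection on $P_0$, chosen flat if possible. We apply Lemma~\ref{poles} with
\begin{equation}\label{euler}
e(\xi)=-\frac1{2\pi}\int_YF_0\wedge\xi ,
\end{equation}
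and we let $M$ be the blow-up of $M_0$ at the initial points of the arcs $c_j$.

\begin{lem}\label{exist}
For these poles, \eqref{metric} defines a smooth invariant anti-self-dual orbifold metric on $M$.
\end{lem}

\begin{proof}
Near a blown-up point take coordinates $(z,w)$ in which the circle rotates $w$. The function $z$ and a moment map identify the orbit space of the blow-up with a half-space. The exceptional sphere lies over a vertical segment, whose upper end is a fixed point with weights $(1,-1)$. Thus we may identify $M/S^1$ with $Y$ so that the exceptional spheres lie over the $c_j$. The action then defines a circle orbibundle $P\to Y\setminus\{q_j\}$. The function $w$ trivializes $P_0$ locally, and its pull-back vanishes simply on the exceptional sphere. So the curvature class of $P$ is represented by the current $F_0+2\pi\sum[c_j]$. The sign is fixed by the flat model $\eta_0$ at $q_j$.

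To find $\eta$ it suffices to show that the current
$$T(\alpha)=\int_Y(*dV-F_0)\wedge\alpha-2\pi\sum_j\int_{c_j}\alpha$$
is exact. By Stokes' theorem, $T(du)=0$ for every smooth $u$ that vanishes on $\partial Y$. For $\xi\in\HH$ we have
$$\int_Y*dV\wedge\xi=\int_Yd(V-1)\wedge*\xi=0,$$
because $*\xi$ is closed and $V-1$ vanishes on $\partial Y$. So $T(\xi)=0$ by (i) and \eqref{euler}. Every closed compactly supported $1$-form has the form $\xi-du$. By Poincar\'e duality $T$ is exact, and $P$ has a connection with $d\eta=*dV$. By Lemma~\ref{jt}, $g$ is anti-self-dual.

It remains to extend $g$ over the fixed set. This is a local computation, as in \cite{LeB91a}. Near $\partial Y$, by \eqref{expansion}, we can write $\eta=dt+\alpha$ with $\alpha$ smooth in $(x,s)$. Then
$$y^2(Vh+V^{-1}\eta^2)=V|dx|^2+V^{-1}(dy^2+y^2\eta^2)+\frac{V-V^{-1}}{4s}\,ds^2$$
is a smooth metric in the orbifold chart $(x,ye^{it})$.

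Near $q_j$ use normal coordinates $v\in\R^3$, with $r=|v|$. Then $V-\frac12\coth r$ is smooth, so we can write $\eta=\eta_0+\alpha$ with $\alpha$ smooth. On the flat model $\C^2$, the functions $v^i$ and $r$ are quadratic polynomials, and $r\eta_0$ is a smooth form. Hence $V-\frac1{2r}$, $r^{-2}(V^{-1}-2r)$ and $r^{-2}(h-|dv|^2)$ are smooth on $\C^2$. It follows that $Vh+V^{-1}\eta^2$ differs from the flat metric by a smooth tensor vanishing at the origin.

These charts attach to $P$ the same linear models of the fixed set as those of $M$. So the resulting orbifold is equivariantly diffeomorphic to $M$.
\end{proof}

\begin{lem}\label{vanish}
The metric $g$ is equivariantly unobstructed.
\end{lem}

\begin{proof}
Let $\psi$ be an invariant solution of $D^*\psi=0$. It is smooth, by ellipticity. Let $Y'$ be the interior of $Y$ minus the poles. Using \eqref{frame}, define a trace-free symmetric tensor on $Y'$ by
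$$S_{ik}=\Omega^2\,\big\langle\psi(\Omega^2\omega^i),\Omega^2\omega^k\big\rangle_g .$$

\textit{Step 1: estimates.} The forms $\Omega^2\omega^i$ have constant $g$-length, and $|d\phi|_h=\Omega V^{1/2}|d\phi|_g$ for any function $\phi$ on $Y'$. Near $\partial Y$ use the coframe $dx^1/y$, $dx^2/y$, $dy/y$, whose connection coefficients are bounded. In the chart $(x,ye^{it})$ the first derivatives of $\Omega^2\omega^i$ are $O(1/y)$. Hence
\begin{equation}\label{decay}
|S|_h+|\nabla S|_h=O(y^2)\quad\text{near }\partial Y .
\end{equation}
Near $q_j$ use a smooth coframe $e^i=dv^i+O(r^2)$. By the expansions in the proof of Lemma~\ref{exist}, $\omega^i$ differs from a constant form on $\C^2$ by a form with bounded first derivatives. Hence
\begin{equation}\label{pole}
|S|_h=O(1),\qquad|\nabla S|_h=O(r^{-1/2})\quad\text{near }q_j .
\end{equation}

\textit{Step 2: $S$ is divergence-free.} Vary $(h,V,\eta)$ by $(\dot h,\dot V,\dot\eta)$, compactly supported in $Y'$. This gives a variation $\dot g$ on $M$, and $\int_M\langle\psi,D\dot g\rangle=0$. At $g$ we have $A=0$, $\Ric_h=-2h$ and $\vol_g=\Omega^4V\vol_h\wedge\,\eta$. So Lemma~\ref{jt} gives
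\begin{equation}\label{pairing}
\int_{Y'}\big\langle S,\ \Ric'_h(\dot h)+2\dot h+\nabla\dot A\big\rangle\vol_h=0 ,
\end{equation}
where $\Ric'_h$ is the linearized Ricci tensor. Put $\xi=V^{-1}\dv S$. If $\dot h=0$, then $V\dot A=*d\dot\eta-d\dot V$, and \eqref{pairing} becomes
$$\int_{Y'}\langle\xi,*d\dot\eta-d\dot V\rangle\vol_h=0 .$$
Therefore $\xi$ is closed and coclosed on $Y'$.

By \eqref{pole}, $|\xi|_h=O(r^{1/2})$ near $q_j$. On a punctured ball, $\xi$ is thus the differential of a bounded harmonic function. So $\xi$ extends smoothly over $q_j$, and it vanishes there. By \eqref{decay}, the components of $\xi$ in the coordinates $(x,y)$ are $O(y)$. Integrating from the boundary gives a primitive $u=O(y^2)$ near $\partial Y$. Hence $\xi\in\HH$, and $\xi=0$ by Lemma~\ref{poles}(ii).

\textit{Step 3: $S=0$.} Since $\dv S=0$, the last term of \eqref{pairing} drops out. On trace-free, divergence-free tensors the adjoint of $\Ric'_h$ is half the Lichnerowicz Laplacian, which here is $\nabla^*\nabla-6$. Hence
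$$\nabla^*\nabla S=2S\quad\text{on }Y' .$$
A bounded solution of this equation extends smoothly across a point in dimension three. By \eqref{decay}, $S$ and $\nabla S$ are square integrable. We may therefore integrate by parts, and we get $\int|\nabla S|^2=2\int|S|^2$.

We finish as in Koiso's proof of the rigidity of hyperbolic metrics \cite{Koi78}. Commuting derivatives and using $\dv S=0$ gives
$$0\le\frac12\int|\nabla_iS_{jk}-\nabla_jS_{ik}|^2=\int|\nabla S|^2-3\int|S|^2=-\int|S|^2 .$$
Thus $S=0$, and so $\psi=0$.
\end{proof}

\section{Hyperbolic orbit spaces}\label{orbit}

We now show that Theorem~\ref{ansatz} reaches every circle action with a fixed point. The $3$-dimensional input is the following.

\begin{thm}\label{hyperbolic}
Let $Y_0$ be a compact connected oriented $3$-orbifold with non-empty boundary, whose singular locus is a link $K$ in the interior. There is a finite union $\gamma$ of disjoint properly embedded arcs, disjoint from $K$, with the following property. The orbifold $Y$ obtained by giving $\gamma$ the isotropy group $\Z_7$ is hyperbolic with totally geodesic boundary.

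If $K$ is empty, then $\gamma$ can be taken to consist of two arcs for each boundary component, each homotopic into $\partial Y_0$ relative to its ends.
\end{thm}

We use three known facts.
\begin{enumerate}[(a)]
\item Let $Z$ be a compact connected oriented $3$-manifold. Let $F$ be a non-empty union of boundary components, the others being tori. Let $t$ be a finite union of disjoint proper arcs with ends in $F$, with at least three ends on each component of $F$. After a homotopy of $t$ relative to its ends, the interior of the double of $Z\setminus t$ along $F\setminus t$ has a complete hyperbolic metric of finite volume, invariant under the reflection. Indeed, by Myers \cite[Theorem 1.1]{Mye93} the exterior of $t$ can be made irreducible, boundary-irreducible, atoroidal and anannular. Thurston's hyperbolization theorem then applies to this exterior, with the tori and the annuli around $t$ as parabolic locus.

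\item A hyperbolic $3$-manifold of finite volume has disjoint embedded cusp neighborhoods on whose boundaries the shortest closed geodesic has length $1$. This follows from Shimizu's lemma. These neighborhoods are permuted by all isometries.

\item Let $\mu$ be a simple closed geodesic on the boundary of a cusp neighborhood, with $m\cdot\operatorname{length}(\mu)>2\pi$. Then the cusp can be replaced by a negatively curved orbifold solid torus with meridian $\mu$ and core of order $m$. Every isometry of the flat torus that preserves $\pm[\mu]$ extends over it. This is the warped product of the Gromov--Thurston $2\pi$-theorem \cite{BH96}, applied to the class $m\mu$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{hyperbolic}]
Call a compact orbifold a \textit{piece} if it is half of a closed negatively curved orbifold, cut along the mirror of an isometric reflection. We build $Y$ out of pieces.

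First consider a tubular neighborhood of a component of $K$, of order $m$. Apply (a) to $Z=T^2\times[0,1]$, $F=T^2\times\{1\}$ and two arcs, and choose cusp neighborhoods as in (b). Then pass to the cover given by $7\Z^2\subset\pi_1(T^2)$. The arcs lift to arcs whose meridians have length at least $1$, and every slope on the cusp $T^2\times\{0\}$ now has length at least $7$. Since $7>2\pi$, we can use (c) to fill the doubled arcs with order $7$ and the two copies of this cusp with order $m$, symmetrically. The resulting piece is the tubular neighborhood, together with a system of arcs of order $7$ that end on its boundary.

Next let $Z$ be the complement of these tubular neighborhoods, and let $F=\partial Z$. Join each end of the arcs just constructed to $\partial Y_0$ by an arc in $Z$. Add two boundary-parallel arcs at each component of $\partial Y_0$. By (a), (b) and (c), after a homotopy of these arcs we get a piece in which they have order $7$. Let $\gamma$ be the union of all the arcs. It has no closed component, and it has the stated form if $K$ is empty.

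The double $DY$ is obtained by gluing finitely many pieces along their boundaries. The universal cover of a piece is a convex region in a negatively curved Hadamard manifold, bounded by disjoint totally geodesic planes. Hence the universal cover of $DY$ is a tree of such regions, and so it is a contractible manifold.

We claim that $\pi_1^{\mathrm{orb}}(DY)$ contains no $\Z^2$. Such a subgroup would either fix a vertex of the tree or act by translations on a line in it. The first case contradicts Preissmann's theorem. In the second case an element of infinite order fixes the line pointwise, so it preserves two boundary planes of one region. Its unique axis would then lie in both planes, which is impossible.

Since $DY$ is a good orbifold, it is finitely covered by a manifold \cite[Corollary 1.3]{BLP05}. We may take this cover to be regular over the quotient of $DY$ by the reflection. The covering manifold is closed, orientable and aspherical, and its fundamental group contains no $\Z^2$. So it is hyperbolic, by geometrization. A smooth finite group action on a closed hyperbolic $3$-manifold is conjugate to an isometric one \cite{DL09}. Thus $DY$ has a hyperbolic metric invariant under the reflection, and the mirror $\partial Y$ is totally geodesic.
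\end{proof}

By attaching funnels, we identify $Y$ with the conformal compactification of a convex cocompact hyperbolic orbifold. The next lemma realizes it as an orbit space.

\begin{lem}\label{parabolic}
Let $X_0$ be as in Proposition~\ref{normal}, let $Y_0=X_0/S^1$, and let $\gamma$ and $Y$ be as in Theorem~\ref{hyperbolic}. Suppose that $\gamma$ has $n$ components. Then there is an orbifold $M_0$ over $Y$ as in Section~\ref{construction}, whose minimal resolution is obtained from $X_0$ by $5n$ equivariant blow-ups. If $X_0=S(Y_0)$, then $P_0$ has a flat connection.
\end{lem}

\begin{proof}
Over a tubular neighborhood of an arc, $X_0$ is $\Delta\times\CP^1$, where $\Delta$ is the unit disc and the circle rotates $\CP^1$. Let $\Z_7$ act on another copy of $\Delta\times\CP^1$ by $(z,w)\mapsto(\zeta z,\zeta^{-2}w)$. Away from the central fibers, the map
$$(z,w)\longmapsto(z^7,z^2w)$$
identifies the quotient equivariantly with $\Delta\times\CP^1$. Gluing in this quotient along each arc defines $M_0$. Its orbit space is $Y$, which we orient so that $M_0$ has the orientation used in Section~\ref{construction}. Its singular points are the two points $z=0$, $w\in\{0,\infty\}$ on each new fiber.

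Both local models are toric. The fan of $\C\times\CP^1$ has rays $(0,1)$, $(1,0)$, $(0,-1)$, and that of the quotient has rays $(0,1)$, $(7,2)$, $(0,-1)$. Five successive toric blow-ups of the first fan add the rays
$$(1,1),\quad(2,1),\quad(3,1),\quad(4,1),\quad(7,2).$$
The central fiber becomes a chain of spheres with self-intersections $-2,-2,-3,-1,-2,-4$, in which the $(-1)$-sphere corresponds to $(7,2)$. So the new fan is the minimal resolution of the second one.

If $X_0=S(Y_0)$, then off the fixed set there is a global angular coordinate $t$. We may choose the local models so that
$$dt=d\arg w+\tfrac27\,d\arg(z^7).$$
Each arc is trivial in $H_1(Y_0,\partial Y_0)$. Hence there is a closed $1$-form $\lambda$ on $Y_0\setminus\gamma$ that equals the angular form $d\arg(z^7)$ near each arc. Then $dt-\frac27\lambda$ extends to a flat connection on $P_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
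Take $X_0\sim X$ from Proposition~\ref{normal}, and $M_0$ from Lemma~\ref{parabolic}. By Theorem~\ref{ansatz}, a blow-up $M$ of $M_0$ at $N$ smooth fixed points has an equivariantly unobstructed anti-self-dual metric. Applying Proposition~\ref{glue} at each singular point, we obtain such a metric on the minimal resolution $X_1$ of $M$. This manifold is obtained from $X_0$ by $5n+N$ equivariant blow-ups, so $X_1\sim X$. By \eqref{common}, $X$ and $X_1$ have a common iterated blow-up $\widetilde X$. Proposition~\ref{glue}, with $\Gamma$ trivial, now gives invariant anti-self-dual metrics on $\widetilde X$ and on all its iterated equivariant blow-ups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spun}]
In the preceding proof we may take $X_0$ to be the spin itself. Then $K$ is empty, $n=2c$, and $P_0$ has a flat connection. So any $N\ge2b_2(Y)$ is allowed, and $X_1$ is the spin blown up $10c+N$ times. If the interior of $Y$ is already convex cocompact hyperbolic, we apply Theorem~\ref{ansatz} directly to the trivial bundle.
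\end{proof}

\begin{ex}\label{examples}
Let $Y$ be $S^3$ minus $j+1$ open balls. Then $S(Y)$ is the connected sum of $j$ copies of $S^2\times S^2$, and $12j+10$ blow-ups suffice. Hence $j\CP^2\#k\CPb$ has a circle-invariant anti-self-dual metric for all $k\ge13j+10$.

Next let $Y$ be a closed connected oriented $3$-manifold $\Sigma$ minus an open ball. Then $\pi_1(S(Y))=\pi_1(\Sigma)$, and $10+2b_1(\Sigma)$ blow-ups suffice. If $\Sigma$ is a rational homology sphere, then so is $S(Y)$, and we obtain an anti-self-dual manifold with fundamental group $\pi_1(\Sigma)$ and $b_2=10$.
\end{ex}

\section{Appendix: Equivariant gluing}\label{appendix}

Connected sums of anti-self-dual spaces go back to Donaldson and Friedman \cite{DF89} and Floer \cite{Flo91}. Symmetries are treated in \cite{PP95}, and orbifolds in \cite{KS01}. We follow the cylindrical method of \cite{Flo91,KS01}. We include the proof because we assume only that the \textit{invariant} obstructions vanish. All tensors below are circle-invariant.

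\begin{proof}[Proof of Proposition~\ref{glue}]
Let $(M_1,g_1,p_1)=(M,g,p)$. Let $(M_2,g_2,p_2)$ be $\widehat R$ with an invariant metric and its added point, the circle acting with the same weights as at $p$. Both are equivariantly unobstructed.

For any metric $g$ and any small symmetric tensor $k$, transport $W^+(g+k)$ to $S^2_0\Lambda^+_g$ by the isometry $(1+g^{-1}k)^{1/2}$. We write the result as
$$\mathcal W_g(k)=W^+(g)+D_gk+\mathcal N_g(k).$$
Here $\mathcal N_g(k)$ is a sum of contractions of $k\otimes\nabla^2k$, $\nabla k\otimes\nabla k$ and $\mathrm{Rm}\otimes k\otimes k$, with coefficients smooth in $k$.

\medskip

\textit{Step 1: right inverses on cylindrical ends.} Let $r_i$ be a smooth positive invariant function on $M_i\setminus p_i$ that equals the distance to $p_i$ near $p_i$. Put $t_i=-\log r_i$ and $\hat g_i=r_i^{-2}g_i$. In normal coordinates, which are equivariant,
$$\hat g_i=dt_i^2+g_{S^3/\Gamma}+O(e^{-2t_i}),$$
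with the same bound for all derivatives. Define
$$\|k\|_l=\sum_{j\le l}\big\|w_i\nabla^jk\big\|_{L^3(\hat g_i)},\qquad w_i=e^{2t_i/3}.$$
By conformal covariance, $\|\cdot\|_0$ on the target of $D$ corresponds to the $L^3(g_i)$ norm. On the domain, $\|\cdot\|_2$ corresponds to a norm equivalent to $\sum_{j\le2}\|r_i^{j-2}\nabla^jk\|_{L^3(g_i)}$. On tensors with $k(p_i)=0$, this last norm is bounded by a multiple of the $W^{2,3}$ norm. Indeed, Hardy's inequality in dimension $4>3$ controls $r_i^{-1}\nabla k$, and the one-dimensional Hardy inequality along rays then controls $r_i^{-2}k$.

On $M_i$, the operator $D^*(DD^*)^{-1}:L^3\to W^{2,3}\subset C^0$ is a right inverse of $D$. Given a tensor $k$ in its image, cut off the invariant linear vector field $x\mapsto\frac12k(p_i)x$, and subtract from $k$ the Lie derivative of $g_i$ along it. This makes $k(p_i)=0$ and does not change $Dk$. We obtain a right inverse $Q_i$ of $D_{\hat g_i}$ with $\|Q_i\phi\|_2\le C\|\phi\|_0$.

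\medskip

\textit{Step 2: the glued metric.} For large $T$, join the two ends by setting $t_1+t_2=2T$. The resulting orbifold is $M$ with a neighborhood of $p$ replaced by $R$. Let $g_T$ equal $\hat g_i$ where $t_i\le T-1$, and interpolate by a cut-off function in between. Define the norms $\|\cdot\|_l$ using $g_T$ and the weight $w$ that equals $w_i$ where $t_i\le T$. Then
$$\|W^+(g_T)\|_0\le Ce^{-4T/3}.$$
Here and below, $C$ does not depend on $T$. The metrics $g_T$ have uniformly bounded geometry, and $w$ is bounded below. So the embedding $W^{2,3}\subset C^0\cap W^{1,6}$ gives, for small $k$ and $k'$,
$$\|\mathcal N_{g_T}(k)-\mathcal N_{g_T}(k')\|_0\le C\big(\|k\|_2+\|k'\|_2\big)\|k-k'\|_2 .$$

Write a section $\phi$ as $\phi_1+\phi_2$, where $\phi_i$ is its restriction to $\{t_i\le T\}$. Let $\beta_i$ be a cut-off function that equals $1$ for $t_i\le\frac32T$ and $0$ for $t_i\ge\frac32T+1$. Set
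$$Q'\phi=\beta_1Q_1\phi_1+\beta_2Q_2\phi_2 .$$
On the support of $\beta_i$ we have $w\le w_i$ and $g_T-\hat g_i=O(e^{-T})$. On the support of $d\beta_i$ we have $w\le e^{-2T/3}w_i$. Hence $\|Q'\|\le C$ and $\|D_{g_T}Q'-1\|\le Ce^{-2T/3}$. So $D_{g_T}$ has a uniformly bounded right inverse $Q$.

For large $T$, the contraction principle gives a solution $k=Q\phi$ of $\mathcal W_{g_T}(k)=0$ with $\|k\|_2\le Ce^{-4T/3}$. The derivative $L$ of $\mathcal W_{g_T}$ at $k$ is surjective, because $LQ$ is close to the identity.

\medskip

\textit{Step 3: smoothness.} Fix such a $T$, and write $D=D_{g_T}$. The leading coefficients of $LD^*:W^{4,3}\to L^3$ are continuous and uniformly close to those of $DD^*$, and the remaining terms are compact. So $LD^*$ is elliptic and Fredholm. Since $L$ is surjective and smooth tensors are dense, there is a finite-dimensional space $\mathcal K$ of smooth tensors such that
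$$W^{4,3}\oplus\mathcal K\longrightarrow L^3,\qquad(u,\kappa)\longmapsto L(D^*u+\kappa)$$
is surjective. Let $k'$ be smooth and close to $k$ in $W^{2,3}$. By the implicit function theorem there is a small pair $(u,\kappa)$ with
$$\mathcal W_{g_T}(k'+\kappa+D^*u)=0 .$$
This is a quasilinear elliptic equation of fourth order for $u$, with smooth coefficients. Its lower-order terms are $O(1+|\nabla^3u|^2)$, and so they lie in $L^6$. Thus $u\in W^{4,6}\subset C^{3,1/3}$, and Schauder theory shows that $u$ is smooth.

The metric $g_T+k'+\kappa+D^*u$ is therefore smooth, invariant and anti-self-dual. The derivative of $\mathcal W_{g_T}$ there is close to $L$, so it is surjective. Hence this metric is equivariantly unobstructed.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS12} M. Abreu and R. Sena-Dias, \textit{Scalar-flat K\"ahler metrics on non-compact symplectic toric 4-manifolds}, Ann. Global Anal. Geom. 41 (2012), 209--239.

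\bibitem{AKO} H. Arg\"uz, M. Kalafat and Y. Ozan, \textit{Self-dual metrics on non-simply connected 4-manifolds}, arXiv:1108.0433.

\bibitem{BL17} C. J. Bishop and C. LeBrun, \textit{Anti-self-dual 4-manifolds, quasi-Fuchsian groups, and almost-K\"ahler geometry}, arXiv:1708.03824.

\bibitem{BH96} S. Bleiler and C. Hodgson, \textit{Spherical space forms and Dehn filling}, Topology 35 (1996), 809--833.

\bibitem{BLP05} M. Boileau, B. Leeb and J. Porti, \textit{Geometrization of 3-dimensional orbifolds}, Ann. of Math. 162 (2005), 195--290.

\bibitem{CS04} D. M. J. Calderbank and M. A. Singer, \textit{Einstein metrics and complex singularities}, Invent. Math. 156 (2004), 405--443.

\bibitem{DL09} J. Dinkelbach and B. Leeb, \textit{Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds}, Geom. Topol. 13 (2009), 1129--1173.

\bibitem{DF89} S. Donaldson and R. Friedman, \textit{Connected sums of self-dual manifolds and deformations of singular spaces}, Nonlinearity 2 (1989), 197--239.

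\bibitem{Fen24} Y. Feng, \textit{Examples of toric scalar-flat K\"ahler surfaces with mixed-type ends}, arXiv preprint, 2024.

\bibitem{Fin78} R. Fintushel, \textit{Classification of circle actions on 4-manifolds}, Trans. Amer. Math. Soc. 242 (1978), 377--390.

\bibitem{Flo91} A. Floer, \textit{Self-dual conformal structures on $l\CP^2$}, J. Differential Geom. 33 (1991), 551--573.

\bibitem{Fuj00} A. Fujiki, \textit{Compact self-dual manifolds with torus actions}, J. Differential Geom. 55 (2000), 229--324.

\bibitem{JT85} P. E. Jones and K. P. Tod, \textit{Minitwistor spaces and Einstein--Weyl spaces}, Classical Quantum Gravity 2 (1985), 565--577.

\bibitem{Joy95} D. Joyce, \textit{Explicit construction of self-dual 4-manifolds}, Duke Math. J. 77 (1995), 519--552.

\bibitem{Kar99} Y. Karshon, \textit{Periodic Hamiltonian flows on four dimensional manifolds}, Mem. Amer. Math. Soc. 141 (1999), no. 672.

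\bibitem{Kim93} J. Kim, \textit{On the scalar curvature of self-dual manifolds}, Math. Ann. 297 (1993), 235--251.

\bibitem{Koi78} N. Koiso, \textit{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978), 419--433.

\bibitem{KS01} A. Kovalev and M. Singer, \textit{Gluing theorems for complete anti-self-dual spaces}, Geom. Funct. Anal. 11 (2001), 1229--1281.

\bibitem{Kui50} N. H. Kuiper, \textit{On compact conformally Euclidean spaces of dimension $>2$}, Ann. of Math. 52 (1950), 478--490.

\bibitem{LeB91a} C. LeBrun, \textit{Explicit self-dual metrics on $\CP_2\#\cdots\#\CP_2$}, J. Differential Geom. 34 (1991), 223--253.

\bibitem{LeB91b} C. LeBrun, \textit{Scalar-flat K\"ahler metrics on blown-up ruled surfaces}, J. Reine Angew. Math. 420 (1991), 161--177.

\bibitem{LM08} C. LeBrun and B. Maskit, \textit{On optimal 4-dimensional metrics}, J. Geom. Anal. 18 (2008), 537--564.

\bibitem{Mye93} R. Myers, \textit{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993), 115--127.

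\bibitem{PP95} H. Pedersen and Y. S. Poon, \textit{Equivariant connected sums of compact self-dual manifolds}, Math. Ann. 301 (1995), 717--749.

\bibitem{RS05} Y. Rollin and M. Singer, \textit{Non-minimal scalar-flat K\"ahler surfaces and parabolic stability}, Invent. Math. 162 (2005), 235--270.

\bibitem{SD21} R. Sena-Dias, \textit{Uniqueness among scalar-flat K\"ahler metrics on non-compact toric 4-manifolds}, J. Lond. Math. Soc. 103 (2021), 372--397.

\bibitem{Tau92} C. H. Taubes, \textit{The existence of anti-self-dual conformal structures}, J. Differential Geom. 36 (1992), 163--253.

\end{thebibliography}
\end{document}
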